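\documentclass[12pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\abs}[1]{\left|#1\right|}

\title[A Weil bound for matrix Kloosterman sums]{On a Weil bound for matrix Kloosterman sums attached to free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weil bound for the sum of $\psi(\tr f(g_1,\dots,g_d))$ over $\GL_n(\F_q)^d$, where $f$ is any noncommutative Laurent polynomial of degree $k$. Unless the summand is constant for a formal reason, for large $n$ the sum saves a factor $q^{c_dn^2/k^{10}}$ over every finite field. Once $q \ge 8k^3$ it saves $q^{c_dn^2/k}$, which is the optimal order. As an application, we find the sharp threshold length up to which the traces of all words in random matrices are independent.
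\end{abstract}

\maketitle

\section{Introduction}

Weil's bound \cite{Weil} says that an additive character sum in one variable cancels unless its phase is trivial for a formal reason, and it measures the cancellation by the degree of the phase. Kloosterman sums are the best known example, but the bound owes its usefulness to the fact that it applies to every phase. Character sums over matrices occur in equidistribution problems on homogeneous spaces \cite{ELS}, in random matrix theory over finite fields \cite{GR}, and in the representation theory of general linear groups \cite{Z2}. As far as we know, no bound of comparable generality has been available for them.

Throughout, $\F$ is a finite field of cardinality $q$ and characteristic $p$, and $\psi$ is a non-trivial additive character of $\F$. Erd\'elyi and T\'oth \cite{ET} showed that for invertible $x$ the matrix Kloosterman sum
$$\sum_{g \in \GL_n(\F)} \psi\left(\tr\left(g + xg^{-1}\right)\right)$$
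is $O_n(q^{3n^2/4})$; see also \cite{EST}. Zelingher \cite{Z1} evaluated these sums, and their twisted versions over the solutions of $g_1 \cdots g_r = x$, in terms of modified Hall--Littlewood polynomials. Further families are treated in \cite{Z2, Wan}. Gorodetsky and Rodgers \cite{GR} dealt with the phases $\tr \phi(g)$, where $\phi$ is a polynomial in one variable.

In all of these works the sum is built from class functions of a single matrix and their convolutions. A phase such as $\tr(g_1^2g_2^{-1}g_1g_2^3 + g_1g_2)$ is not given in this form, and general estimates are poorly suited to it. The theorem of Fu and Li \cite{FL} on reductive groups requires a non-degenerate phase. Katz's bound for singular polynomials \cite{KatzSing} needs the dimension of a critical locus, and its constant is exponential in the number of matrix entries. Weyl differencing divides the exponent of the saving by a factor that is exponential in the degree.

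In this work we treat all such phases. Let $\Gamma_d$ be the free group on $x_1,\dots,x_d$. A \emph{Laurent polynomial} is an element $f = \sum_w a_w w$ of the group algebra $\F[\Gamma_d]$. Its \emph{degree} is the largest length of a word in its support, and it is a \emph{polynomial} if no inverses occur. We call $f \neq 0$ \emph{reduced} if the words in its support are cyclically reduced, pairwise non-conjugate, and not $p$-th powers. This is the analog of Weil's condition. The identities $\tr(ab) = \tr(ba)$ and $\tr(a^p) = (\tr a)^p$ turn any $f$ into a constant or into a reduced Laurent polynomial of no larger degree (see Section \ref{subsec:words}).

We begin with polynomials. For a polynomial $R$ in the entries of $X_1,\dots,X_d$, put
$$S_n(f,R) = q^{-dn^2} \sum_{X \in \Mat_n(\F)^d} \psi\left(\tr f(X) + R(X)\right).$$
Our first theorem (proved in Section \ref{subsec:proof-large}) covers essentially the range of $q$ in which Weil's bound is non-trivial.

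\begin{theorem}\label{thm:large}
Let $f$ be a reduced polynomial of degree $k \ge 2$ in any number of variables, and let $\deg R < k$. If $q \ge 4k^2$, then
$$\abs{S_n(f,R)} \le 2\left(\frac{k}{\sqrt q}\right)^{\frac{n^2}{k-1} - n}.$$
\end{theorem}

The coefficient $\frac{1}{k-1}$ is sharp. The extremal sum, attached to $f = x_1^k$, is a modified Hall--Littlewood polynomial (see Appendix \ref{app}). The exponent is positive for $k \le n$, and this range is optimal up to a factor of $2$: by the Amitsur--Levitzki theorem \cite{AL}, there is a reduced polynomial of degree $2n+1$ that vanishes on $\Mat_n$. To prove the theorem, we find on each component of the critical locus a sum of nilpotent chains, and a large affine space that meets the component only at that point.

For a fixed small field, such as $\F_2$, the Betti number bounds outweigh the cancellation provided by Deligne's theorem. Our second theorem (proved in Section \ref{subsec:proof-general}) shows that the exponent still depends polynomially on the degree.

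\begin{theorem}\label{thm:general}
Let $f$ be a reduced polynomial of degree $k$ in any number of variables, and let $\deg R < k$. Then for every finite field,
$$\abs{S_n(f,R)} \le q^{-\lfloor n/(16k^5) \rfloor^2}.$$
\end{theorem}

For small fields the proof uses no cohomology. It bounds the sum in terms of the rank of a multiplication operator on a truncated polynomial ring. This is a form of the polynomial method of Razborov and Smolensky \cite{Sm}, combined with the calculus of Han and Monsky \cite{HM}. The closest earlier result that we know is that of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}, who obtained exponentially small correlation bounds beyond logarithmic degree for a sum of majority functions on disjoint sets of variables. We also amplify by summing over disjoint sets of variables.

Our main theorem (proved in Section \ref{subsec:proof-kl}) allows inverses. Let $\alpha_1,\dots,\alpha_d$ be characters of $\F^\times$, and let $R$ be a polynomial in the entries of $g_1^{\pm1},\dots,g_d^{\pm1}$. We define the \emph{matrix Kloosterman sum attached to $f$} by
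$$\Kl_n(\alpha,f,R) = \sum_{g \in \GL_n(\F)^d} \left(\prod_{i=1}^d \alpha_i(\det g_i)\right) \psi\left(\tr f(g) + R(g)\right).$$

\begin{theorem}\label{thm:kloosterman}
Let $f \in \F[\Gamma_d]$ be reduced of degree $k$, let $\deg R < k$, and put $m = \lfloor n/(16d) \rfloor$. Then for every finite field and every $\alpha$,
$$\abs{\Kl_n(\alpha,f,R)} \le 2q^{-\lfloor m/(16k^5) \rfloor^2} \abs{\GL_n(\F)}^d.$$
If $q \ge 4k^2$, then moreover
$$\abs{\Kl_n(\alpha,f,R)} \le 3\left(\frac{k}{\sqrt q}\right)^{\frac{m^2}{k} - m} \abs{\GL_n(\F)}^d.$$
\end{theorem}

The term $R$ allows arbitrary coefficient matrices in all words shorter than $k$. For instance, after replacing $g_1$ by $xg_1$, the sums of \cite{Z1} with $r \ge 3$ factors correspond to $f = (x_1 \cdots x_{r-1})^{-1}$ and a linear $R$. For those particular sums the exact formula gives more. For fixed $d$, the order $n^2/k$ in the second bound is optimal, as $x_1^k + x_1^{-k}$ shows (see Appendix \ref{app}). We do not obtain the best constant in this exponent, and we do not know whether the order $n^2/k$ persists for small fields.

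Traces of a fixed set of words in Haar unitary matrices are asymptotically Gaussian \cite{Rad, MSS}. Over a fixed finite field, the analogous equidistribution was proved for the powers of a single matrix in \cite{GR, GK}. Theorem \ref{thm:kloosterman} gives it for arbitrary words. Since the dependence on the degree is polynomial, it does so for $n^{2-o(1)}$ words at once (see Section \ref{subsec:applications}).

\begin{theorem}\label{thm:traces}
Let $g_1,\dots,g_d$ be independent uniform elements of $\GL_n(\F)$. Let $w_1,\dots,w_M \in \Gamma_d$ be pairwise non-conjugate words of length at most $k$, none of which is a $p$-th power. Then for all $a_1,\dots,a_M \in \F$,
$$\abs{q^M \Pr\left(\tr w_i(g) = a_i \text{ for all } i\right) - 1} \le 2q^{M - \lfloor n/(256dk^5) \rfloor^2}.$$
In particular, fix $d \ge 2$ and $\varepsilon > 0$, and let the $w_i$ represent all conjugacy classes of such words. As $n \to \infty$, the total variation distance between the law of $(\tr w_i(g))_i$ and the uniform law on $\F^M$ tends to
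$$0 \quad \text{if } k \le \frac{(2-\varepsilon)\log n}{\log(2d-1)}, \qquad\qquad 1 \quad \text{if } k \ge \frac{(2+\varepsilon)\log n}{\log(2d-1)}.$$
\end{theorem}

\section{Preliminaries}

Fix an algebraic closure $\Fbar$ of $\F$. Dimensions of varieties and cohomology groups are taken over $\Fbar$. For a polynomial $\Phi$ in commuting variables, $\Phi_k$ denotes its homogeneous part of degree $k$.

\subsection{Words and reduced polynomials}\label{subsec:words}

The \emph{letters} are $x_1^{\pm1},\dots,x_d^{\pm1}$. Given a word $w = s_1 \cdots s_k$, we extend its letters periodically, so that $s_{i+k} = s_i$ for all integers $i$. The word is \emph{cyclically reduced} if $s_{i+1} \ne s_i^{-1}$ for all $i$, and its \emph{rotations} are the words $s_{i+1} \cdots s_{i+k}$. Two cyclically reduced words are conjugate if and only if they are rotations of each other.

For a non-empty cyclically reduced word $w$, let $e(w)$ be the number of $i \in \mathbb{Z}/k\mathbb{Z}$ with $s_{i+1} \cdots s_{i+k} = w$. Then $w$ is a $p$-th power if and only if $p \mid e(w)$. Hence if $f$ is reduced and $w$ is in its support, then
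\begin{equation}\label{eq:nonzero}
e(w)a_w \ne 0 \text{ in } \F, \text{ and no other rotation of } w \text{ is in the support of } f.
\end{equation}

Let $f$ be arbitrary. Replacing a word by a conjugate does not change $\tr f$. For $a \in \F$, the map $t \mapsto \psi(at^p)$ is an additive character, so it equals $t \mapsto \psi(a't)$ for some $a' \in \F$. Thus a term $aw^p$ may be replaced by $a'w$ without changing $\psi(\tr f)$. Repeating these steps, we find that $\psi(\tr f)$ is either constant, or a constant multiple of $\psi(\tr f^\flat)$ with $f^\flat$ reduced and $\deg f^\flat \le \deg f$.

Let $E(n,k)$ be the supremum of $\abs{S_n(f,R)}$ over all $d$, all reduced polynomials $f$ of degree $k$, and all $R$ of degree less than $k$. The shorter words of $f$ can be absorbed into $R$, so it suffices to consider homogeneous $f$. Note that $E(n,1) = 0$ for $n \ge 1$.

\subsection{Artin--Schreier sheaves}\label{subsec:sheaves}

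Let $\ell \neq p$ be a prime. For a regular function $\Phi$ on a variety, let $\cL(\Phi)$ be the rank one $\overline{\mathbb{Q}}_\ell$-sheaf attached to $\psi \circ \Phi$. We use the trace formula, Poincar\'e duality, Artin vanishing, the basic properties of perverse sheaves \cite{BBD}, and the following results.

\begin{enumerate}
\item[(D1)] If $\Phi$ is defined over $\F$, the Frobenius eigenvalues on $H^i_c(\A^N, \cL(\Phi))$ have absolute value at most $q^{i/2}$ \cite[3.3.4]{WeilII}.
\item[(D2)] If $\Phi$ has degree $\kappa$ prime to $p$ and $\Phi_\kappa$ defines a smooth projective hypersurface, then $\dim H^N_c(\A^N,\cL(\Phi)) = (\kappa-1)^N$ \cite[8.5]{WeilI}.
\item[(D3)] If $\cL$ is lisse on $\A^N$ and $H$ is a general affine hyperplane, then the restriction map $H^j(\A^N,\cL) \to H^j(H,\cL)$ is injective for $j \le N-1$ (Deligne; see \cite[3.4.1]{KatzACT}).
\item[(KL)] The Fourier transform preserves perverse sheaves. The extension by zero of $\cL(uy)$ from $\A^1_u \times \A^1_y$ to $\A^1_u \times \PP^1_y$ is universally locally acyclic over $\PP^1_y$ (\cite{KL}; see \cite[1.3.1.2 and 1.3.2.3]{Laumon}).
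\end{enumerate}

We will also use twice that a complex in ${}^pD^{\ge a}$ on a variety of dimension $\delta$ has no cohomology sheaves in degrees less than $a - \delta$.

\section{Bound for large fields}

In this section we prove Theorem \ref{thm:large}. We first bound the dimension of the critical locus of $\tr f$. We then turn this into an estimate whose constants do not depend on the number of variables.

\subsection{The critical locus of a trace polynomial}

\begin{proposition}\label{prop:critical}
Let $f$ be a homogeneous reduced polynomial of degree $k \ge 2$. Then the critical locus of $X \mapsto \tr f(X)$ has codimension at least $\frac{n^2}{k-1} - n$ in $\Mat_n^d$.
\end{proposition}

\begin{proof}
For a letter $s \in \{x_1,\dots,x_d\}$, let $\partial_s$ be the linear map given on words by $\partial_s w = \sum_{w = w'sw''} w''w'$. The critical locus is defined by the matrix equations $(\partial_s f)(X) = 0$ for all $s$. It is stable under the torus $\mathbb{G}_m \times \mathbb{G}_m^n$, which acts by scaling and by diagonal conjugation. Let $Z$ be one of its irreducible components. Since the torus is connected, $Z$ is stable as well. In particular, $0 \in Z$.

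Fix a word $w = s_1 \cdots s_k$ in the support of $f$. Let $E^s_{u,v} \in \Mat_n^d$ be the tuple with the matrix unit $E_{u,v}$ in the slot $s$ and zeros in the other slots. A \emph{chain} is a sequence $\gamma = (v_a,\dots,v_b)$ of distinct elements of $\{1,\dots,n\}$, called its vertices, indexed by a non-empty interval of integers. We put
$$X^\gamma = \sum_{i=a+1}^b E^{s_i}_{v_{i-1},v_i}.$$

We construct disjoint chains $\gamma_1,\dots,\gamma_r$ as follows. Let $X^{(0)} = 0$ and $I_0 = \{1,\dots,n\}$. If $I_{j-1}$ is non-empty, consider the chains $\gamma$ with vertices in $I_{j-1}$ such that $X^{(j-1)} + X^\gamma \in Z$. Chains with one vertex have this property. Let $\gamma_j$ be such a chain with as many vertices as possible, and put
$$X^{(j)} = X^{(j-1)} + X^{\gamma_j}, \qquad I_j = I_{j-1} \setminus \gamma_j.$$
The process ends when $I_r$ is empty.

Each $\gamma_j = (v_a,\dots,v_b)$ has at most $k-1$ vertices. Otherwise, the $(v_a,v_{a+k-1})$ entry of $(\partial_{s_a}f)(X^{(j)})$ would be the coefficient of $s_{a+1}\cdots s_{a+k-1}$ in $\partial_{s_a}f$. By \eqref{eq:nonzero} this coefficient is $e(w)a_w \neq 0$, whereas $X^{(j)}$ is a critical point. Hence $\abs{I_j} \ge n - j(k-1)$.

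Let $L_j$ be the span of the tuples that would extend $\gamma_j$ at either end, namely
$$E^{s_a}_{u,v_a} \quad \text{and} \quad E^{s_{b+1}}_{v_b,u}, \qquad u \in I_j.$$
The sum $L = L_1 + \dots + L_r$ is direct, and $\dim L_j = 2\abs{I_j}$. We claim that
\begin{equation}\label{eq:isolated}
Z \cap (X^{(r)} + L) = \{X^{(r)}\}.
\end{equation}

Suppose that $X = X^{(r)} + Y_1 + \dots + Y_r \in Z$ with $Y_i \in L_i$ not all zero, and let $j$ be minimal with $Y_j \neq 0$. Then $X$ is the sum of $X^{(j)}$, of $Y_j$, and of a tuple supported on $I_j \times I_j$. For any function $\eta \colon \{1,\dots,n\} \to \mathbb{Z}$, the torus contains a one-parameter subgroup that multiplies all $(u,v)$ entries by $\lambda^{2+\eta(u)-\eta(v)}$. We take $\eta$ to increase by $2$ at each step along each of $\gamma_1,\dots,\gamma_j$, so that $X^{(j)}$ is fixed. Write $\gamma_j = (v_a,\dots,v_b)$. At least one of the following cases occurs.
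\begin{enumerate}
\item Some $E' = E^{s_{b+1}}_{v_b,u_0}$ has a coefficient $c \neq 0$ in $Y_j$. We take $\eta(v_b) = 0$, $\eta(u_0) = 2$, and $\eta = 1$ on $I_j \setminus \{u_0\}$.
\item Some $E' = E^{s_a}_{u_0,v_a}$ has a coefficient $c \neq 0$ in $Y_j$. We take $\eta(v_a) = 0$, $\eta(u_0) = -2$, and $\eta = -1$ on $I_j \setminus \{u_0\}$.
\end{enumerate}
In both cases $E'$ has weight zero, while the other basis vectors of $L_j$ and all entries in $I_j \times I_j$ have positive weight. Letting $\lambda \to 0$, we get $X^{(j)} + cE' \in Z$. Conjugating by a diagonal matrix that rescales only the coordinate $u_0$, we get $X^{(j)} + E' \in Z$. This contradicts the maximality of $\gamma_j$ and proves \eqref{eq:isolated}.

Every component of $Z \cap (X^{(r)} + L)$ has dimension at least $\dim L - \operatorname{codim} Z$. Therefore $\operatorname{codim} Z \ge \dim L$. If $n_0$ is the remainder of $n$ modulo $k-1$, then
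$$\dim L \ge 2\sum_{j \ge 1} \max\left(n - j(k-1), 0\right) = \frac{n^2}{k-1} - n + n_0 - \frac{n_0^2}{k-1} \ge \frac{n^2}{k-1} - n,$$
which completes the proof.
\end{proof}

\subsection{An estimate that is uniform in the number of variables}

The next proposition is a version of Katz's estimate \cite[Theorem 4]{KatzSing} that allows $p \mid k$ and has a constant independent of $N$. The bound for the Betti numbers follows the Lefschetz and specialization method of Wan and Zhang \cite{WZ}.

\begin{proposition}\label{prop:deligne}
Let $\Phi \in \F[y_1,\dots,y_N]$ have degree at most $k$, where $k \ge 2$. Let $B$ be the codimension in $\A^N$ of the critical locus of $\Phi_k$. If $q \ge 4k^2$, then
$$\Bigl| q^{-N} \sum_{y \in \F^N} \psi(\Phi(y)) \Bigr| \le 2\left(\frac{k}{\sqrt q}\right)^B.$$
\end{proposition}

\begin{proof}
Put $\cL = \cL(\Phi)$ and $b_j = \dim H^j(\A^N,\cL) = \dim H_c^{2N-j}(\A^N,\cL(-\Phi))$. By the trace formula and (D1), applied to $-\Phi$, the left hand side is at most $\sum_{j=0}^N b_jq^{-j/2}$. It suffices to show that $b_j = 0$ for $j < B$, and that $b_j \le k^j$ for all $j$.

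\emph{Vanishing.} Let $\jmath \colon \A^N \to \PP^N$ be the inclusion. Let $\Sigma$ be the projectivized critical locus of $\Phi_k$ in the hyperplane at infinity. It has dimension $N-B-1$, and is empty if $B = N$. We claim that $\jmath_!\cL \to R\jmath_*\cL$ is an isomorphism outside $\Sigma$.

Let $P \notin \Sigma$ be a point at infinity. After a linear change of variables, $P$ is the direction of the vector $v = (1,0,\dots,0)$. In the coordinates $t = 1/y_1$ and $z_i = y_i/y_1$, we have $\Phi = u/t^k$, where $u(t,z)$ is a polynomial with $u(0,z) = \Phi_k(1,z)$.

If $\partial_i\Phi_k(v) \ne 0$ for some $i \ge 2$, then $(u,t)$ is a smooth map to $\A^2$ near $P$. By smooth base change, it suffices to treat $\cL(u/t^k)$ on $\A^1 \times \mathbb{G}_m \subset \A^2$. By (KL), pulled back along $y = t^{-k}$, its nearby cycles at $t = 0$ vanish. Hence so does the restriction of its derived direct image to $t = 0$, which is the inertia cohomology of the nearby cycles.

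Otherwise $\partial_1\Phi_k(v) = k\Phi_k(v)$ is non-zero. Then $p \nmid k$ and $u(P) \neq 0$. \'Etale locally, $\Phi = \tau^{-k}$ for the smooth function $\tau = tu^{-1/k}$. The sheaf $\cL(\tau^{-k})$ is totally wild at $\tau = 0$, and the claim again follows by smooth base change.

Since $\jmath$ is affine, $\jmath_!\cL[N]$ and $R\jmath_*\cL[N]$ are perverse. The cone $\mathcal{C}$ of the map between them lies in ${}^pD^{\ge -1}$ and is supported on $\Sigma$. It is therefore concentrated in degrees at least $B-N$. For $j < B \le N$, both outer terms of the exact sequence
$$H^j_c(\A^N,\cL) \to H^j(\A^N,\cL) \to H^{j-N}(\PP^N,\mathcal{C})$$
vanish, so $b_j = 0$.

\emph{Betti numbers.} Clearly $b_0 \le 1$. Let $1 \le j \le N$. Applying (D3) repeatedly and then duality, we get $b_j \le \dim H^j_c(\A^j,\cL(Q))$ for some polynomial $Q$ of degree at most $k$ over $\Fbar$.

Choose $\kappa \in \{k,k+1\}$ prime to $p$. Let $\mathcal{P}$ be the vector space of polynomials of degree at most $\kappa$ on $\A^j$, and let $\delta = \dim \mathcal{P}$. Evaluation is a closed embedding $\A^j \to \mathcal{P}^\vee$. Let $\mathcal{K}$ be the Fourier transform of the direct image of $\overline{\mathbb{Q}}_\ell[j]$ under this embedding. It is perverse by (KL), and the stalk of $\mathcal{H} = \mathcal{H}^{-\delta}(\mathcal{K})$ at $Q$ is $H^j_c(\A^j,\cL(Q))$. By (D2), $\mathcal{H}$ is lisse of rank $(\kappa-1)^j$ on a dense open set $U$.

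Let $i$ be the inclusion of the complement of $U$. The complex $i^!\mathcal{K}$ lies in ${}^pD^{\ge 0}$, so it is concentrated in degrees greater than $-\delta$. Hence $\mathcal{H}$ embeds in the direct image of $\mathcal{H}|_U$. Since $\mathcal{P}$ is normal, the stalks of this direct image have dimension at most $(\kappa-1)^j \le k^j$.
\end{proof}

\subsection{Proof of the theorem for large fields}\label{subsec:proof-large}

We may assume that $f$ is homogeneous. Apply Proposition \ref{prop:deligne} to $\Phi = \tr f + R$, whose part of degree $k$ is $\tr f$. By Proposition \ref{prop:critical}, $B \ge \frac{n^2}{k-1} - n$. This proves Theorem \ref{thm:large}. \qed

\section{Bound for general fields}

In this section we prove Theorem \ref{thm:general}. We attach to a homogeneous form a number $\nu \in [0,1]$, which bounds every normalized sum with that leading form. We construct a form of degree $k$ with $\nu \le 1/20$ that is a product of matrices of size polynomial in $k$. Finally, we degenerate $\tr f$ to a sum of many independent copies of such a product.

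\subsection{An invariant of homogeneous forms}

Let $G \in \Fbar[y_1,\dots,y_N]$ be homogeneous of degree $k \ge 1$, possibly zero. It acts by multiplication on
$$A = \Fbar[y_1,\dots,y_N]/(y_1^p,\dots,y_N^p).$$
Since $G^p = 0$ in $A$, this makes $A$ a module over $\Lambda = \Fbar[T]/(T^p)$. Define
$$\rho(G) = \frac{p \cdot \rank\left(G^{p-1} \colon A \to A\right)}{\dim A}, \qquad \nu(G) = 1 - \rho(G).$$
The rank counts the Jordan blocks of size $p$. Thus $A$ is the direct sum of a free $\Lambda$-module and a module of dimension $\nu(G)\dim A$. The number $\nu(G)$ is unchanged by invertible linear substitutions, by multiplication by a non-zero scalar, and by adding unused variables.

\begin{lemma}\label{lem:nu}
Let $G_1,\dots,G_4$ be forms in disjoint sets of variables. The following hold whenever the expressions involved are homogeneous.
\begin{enumerate}
\item If $G_\lambda$ depends polynomially on $\lambda$, and is obtained from $G$ by an invertible linear substitution for each $\lambda \ne 0$, then $\nu(G) \le \nu(G_0)$.
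\item If $\phi$ is any linear map, then $\nu(G) \le \nu(G \circ \phi)$.
\item $\nu(G_1 + G_2) \le \nu(G_1)\nu(G_2)$.
\item $\rho(G_1G_2 + G_3G_4) \ge \frac23\rho(G_1)\rho(G_2)\rho(G_3)\rho(G_4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part is the semicontinuity of rank. The second follows from the first, applied to $G(\lambda y + \phi(y'))$.

For the third part, let $T$ act on a tensor product of $\Lambda$-modules by $T \otimes 1 + 1 \otimes T$. Any finite dimensional module $M$ has a filtration with one-dimensional quotients. Hence $\Lambda \otimes M$ is an iterated extension of copies of $\Lambda$, so it is free. Now decompose the modules attached to $G_1$ and $G_2$ as above. Three of the four summands of their tensor product are free, and the fourth has proportion $\nu(G_1)\nu(G_2)$.

For the last part, the tensor product of the four free summands is a free module over $\Fbar[T_1,\dots,T_4]/(T_1^p,\dots,T_4^p)$, where $T_i$ acts by $G_i$. So it suffices to show that $\rho(Q) \ge 2/3$ for $Q = T_1T_2 + T_3T_4$. The operator $T_1T_2$ on $\Fbar[T_1,T_2]/(T_1^p,T_2^p)$ has one Jordan block of size $p - \abs{u}$ for each integer $\abs{u} < p$, spanned by the monomials $T_1^iT_2^j$ with $i - j = u$. The same holds for $T_3T_4$. The tensor product of blocks of sizes $a$ and $b$ is $\Fbar[s,t]/(s^a,t^b)$, with $Q$ acting by $s+t$. For $0 \le l < a+b-p$, the element $s^l(s+t)^{p-1}$ is non-zero, since it contains the monomial $s^{l+p-b}t^{b-1}$ with coefficient $\pm 1$. These elements have different degrees. Therefore
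$$\rank Q^{p-1} \ge \sum_{u,v \in \mathbb{Z}} \max\left(p - \abs{u} - \abs{v}, 0\right) = \frac{2p^3+p}{3},$$
which gives $\rho(Q) \ge 2/3$.
\end{proof}

\begin{proposition}\label{prop:bias}
If $\Phi \in \F[y_1,\dots,y_N]$ has degree at most $k$, where $k \ge 1$, then
$$\Bigl| q^{-N}\sum_{y \in \F^N} \psi(\Phi(y)) \Bigr| \le \nu(\Phi_k).$$
\end{proposition}

\begin{proof}
Suppose first that $q = p$. For $a \in \F$, let $N_a$ be the number of solutions of $\Phi = a$. This is the rank of multiplication by $1 - (\Phi - a)^{p-1}$ on the algebra of $\Fbar$-valued functions on $\F^N$. Filter this algebra by degree. The associated graded algebra is $A$. Our operator raises the filtration by $k(p-1)$, and it induces multiplication by $-\Phi_k^{p-1}$ on $A$. The rank of a filtered map is at least the rank of its associated graded map, so $N_a \ge \rho(\Phi_k)p^{N-1}$. Since $\sum_a \psi(a) = 0$, we get
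$$\Bigl|\sum_a N_a\psi(a)\Bigr| \le \sum_a \left(N_a - \rho(\Phi_k)p^{N-1}\right) = \nu(\Phi_k)p^N.$$

In general, write $\psi(t) = \psi_0(\mathrm{Tr}_{\F/\F_p}(ct))$ with $c \neq 0$, and write $y_i = \sum_\beta \beta y_{i\beta}$, where $\beta$ runs over a basis of $\F$ over $\F_p$. For $\sigma \in \mathrm{Gal}(\F/\F_p)$, put $y_i^\sigma = \sum_\beta \sigma(\beta)y_{i\beta}$. These linear forms are linearly independent. The function $\mathrm{Tr}_{\F/\F_p}(c\Phi)$ is given by the polynomial $\Phi' = \sum_\sigma \sigma(c)\Phi^\sigma(y^\sigma)$, which has coefficients in $\F_p$ and degree at most $k$. Setting $y^\sigma = 0$ for $\sigma \ne 1$, we get $\nu(\Phi'_k) \le \nu(\Phi_k)$ from Lemma \ref{lem:nu}(2). Now apply the first case to $\Phi'$.
\end{proof}

\subsection{Products of matrices}

\begin{proposition}\label{prop:product}
Let $Y_1,\dots,Y_k$ be $b \times b$ matrices of independent variables, where $b = 8k^3$. Then $\nu(\tr(Y_1 \cdots Y_k)) \le 1/20$.
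\end{proposition}

\begin{proof}
Define forms $G^{[k]}$ of degree $k$ recursively. Let $G^{[1]}$ be a single variable. For $k \ge 2$, let $G^{[k]}$ be a sum of eight products $G^{[\lfloor k/2 \rfloor]}G^{[\lceil k/2 \rceil]}$, with a new set of variables in each of the sixteen factors. We have $\nu(G^{[1]}) = 0$. Grouping the products into four pairs, we get by induction from parts (3) and (4) of Lemma \ref{lem:nu} that
$$\nu(G^{[k]}) \le \left(1 - \tfrac23\left(\tfrac{19}{20}\right)^4\right)^4 < 0.46^4 < \tfrac{1}{20}.$$

We claim that $G^{[k]}$ is a product of $k$ matrices of linear forms, in which the first is a row, the last is a column, and all dimensions are at most $8^{\lceil \log_2 k \rceil}$. Indeed, multiplying two forms concatenates their expressions. Adding eight forms of degree $k \ge 2$ amounts to joining the first rows, joining the last columns, and placing the other matrices in block diagonal form. This multiplies the bound on the dimensions by $8$, and the claim follows by induction.

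Since $8^{\lceil \log_2 k \rceil} \le b$, padding with zeros shows that $G^{[k]}$ is obtained from $\tr(Y_1 \cdots Y_k)$ by a linear substitution. We conclude by Lemma \ref{lem:nu}(2).
\end{proof}

\subsection{Proof of the theorem for general fields}\label{subsec:proof-general}

Let $h = \lfloor n/(16k^5) \rfloor$. We may assume that $h \ge 1$, that $k \ge 2$, and that $f$ is homogeneous.

If $q > 20^k$, then $q \ge 4k^2$ and $k \le q^{1/4}$. Since $n \ge 16k^5h$, Theorem \ref{thm:large} gives
$$\abs{S_n(f,R)} \le 2q^{-n^2/(8k)} \le q^{-h^2}.$$

If $q \le 20^k$, then by Proposition \ref{prop:bias} it suffices to show that
\begin{equation}\label{eq:nu-trace}
\nu(\tr f) \le 20^{-kh^2}.
\end{equation}
We use a degeneration by quadratic weights, which goes back to Strassen \cite{St}; see \cite{VC} for longer products.

Fix a word $w = s_1 \cdots s_k$ in the support of $f$, and let $b = 8k^3$. Since $2k^2hb \le n$, we can choose disjoint blocks of $b$ coordinates, indexed by the pairs $(i,z)$ with $i \in \mathbb{Z}/k\mathbb{Z}$ and $0 \le z < 2kh$. For $1 \le i \le k$ and all $z,z'$, put a $b \times b$ matrix of variables $Y^i_{z,z'}$ in the slot $s_i$, in block row $(i-1,z)$ and block column $(i,z')$. Set all other entries equal to zero. Only the rotations of $w$ can then have non-zero trace among the words of length $k$. By \eqref{eq:nonzero}, $\tr f$ becomes the non-zero multiple $e(w)a_w\Psi$ of
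$$\Psi = \sum_{z_0,\dots,z_{k-1}} \tr\left(Y^1_{z_0,z_1} \cdots Y^{k-1}_{z_{k-2},z_{k-1}}Y^k_{z_{k-1},z_0}\right).$$

Multiply $Y^i_{z,z'}$ by $\lambda^{(k-1)(z-z')^2}$ for $i < k$, and multiply $Y^k_{z,z'}$ by $\lambda^{-(z-z')^2}$. The term indexed by $(z_0,\dots,z_{k-1})$ is multiplied by $\lambda$ to the power
$$(k-1)\sum_{i=1}^{k-1}(z_i - z_{i-1})^2 - (z_{k-1} - z_0)^2.$$
By the Cauchy--Schwarz inequality, this integer is non-negative, and it is zero exactly when $z_0,\dots,z_{k-1}$ is an arithmetic progression. So at $\lambda = 0$ we obtain the part $\Psi_0$ of $\Psi$ indexed by arithmetic progressions.

A progression is determined by its terms in any two positions. Hence different terms of $\Psi_0$ involve disjoint sets of variables. There are at least $kh^2$ terms, since we may take any first term $0 \le z_0 < kh$ and any difference in $\{0,\dots,h-1\}$. By Lemma \ref{lem:nu} and Proposition \ref{prop:product},
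$$\nu(\tr f) \le \nu(\Psi) \le \nu(\Psi_0) \le 20^{-kh^2}.$$
This proves \eqref{eq:nu-trace} and Theorem \ref{thm:general}. \qed

\section{Bound for matrix Kloosterman sums}

In this section we reduce Laurent polynomials to polynomials. We average over the cosets of an abelian unipotent group, on which both $g_i$ and $g_i^{-1}$ are affine functions. On all but very few cosets, a linear substitution turns the leading form of the phase into the trace of a reduced polynomial, whose variables are indexed by pairs of consecutive letters. We then prove Theorem \ref{thm:kloosterman} and give two applications.

\subsection{Subspaces in almost general position}

Let $V = \F^n$, and suppose that $m = \lfloor n/(16d) \rfloor \ge 1$. Fix linearly independent subspaces $W_1,\dots,W_d \subset V$ of dimension $2m$. Given $g \in \GL_n(\F)^d$, we attach a subspace to each letter by
$$W_{x_i} = W_i, \qquad W_{x_i^{-1}} = g_i^{-1}W_i.$$
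For $1 \le i \le d$, consider the linear map
$$\sigma_i \colon \bigoplus_t W_t \oplus \bigoplus_{t \ne x_i^{-1}} W_t \to V, \qquad \left((v_t),(v'_t)\right) \mapsto \sum_t v_t + g_i\sum_{t \ne x_i^{-1}} v'_t,$$
where $t$ runs over the letters. We call $g$ \emph{good} if $\dim\ker\sigma_i \le m/(2d)$ for every $i$. The next lemma is proved by revealing the matrices one vector at a time, a standard technique for word maps (compare \cite{LS}).

\begin{lemma}\label{lem:good}
The proportion of $g \in \GL_n(\F)^d$ that are not good is at most $q^{-m^2}$.
\end{lemma}

\begin{proof}
Fix $i$. We list the images under $\sigma_i$ of a basis of its domain. Start with bases of $W_1,\dots,W_d$. In the first stage, reveal $g_j^{-1}v$ for each $j$ and each basis vector $v$ of $W_j$. We now have a basis of every $W_t$. In the second stage, reveal $g_iv$ for each $t \ne x_i^{-1}$ and each basis vector $v$ of $W_t$. The list has $2m(4d-1) \le n/2$ vectors, and $\dim\ker\sigma_i$ is the number of them that lie in the span of their predecessors.

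Before each step, let $U$ be the span of the vectors listed so far. Conditionally on the previous steps, each $g_j$ is uniform among the invertible maps that extend a known isomorphism between two subspaces of $U$. Call a step \emph{forced} if the vector to which $g_j^{\pm1}$ is applied lies in the subspace on which $g_j^{\pm1}$ is known. If a step is not forced, its outcome is uniform in the set-theoretic complement of a subspace of $U$. It then lies in $U$ with probability at most $\abs{U}/\abs{V} \le q^{-n/2}$. In this event we call the step a \emph{collision}.

No step of the first stage is forced. At the start of the second stage, $g_i$ is known on $W_{x_i^{-1}}$. So the number of forced steps is $\sum_t \dim W_t - \dim\sum_t W_t$, which is the number of collisions in the first stage. Hence $\dim\ker\sigma_i$ is at most twice the total number of collisions.

If $g$ is not good, then for some $i$ there are at least $r = \lceil m/(4d) \rceil$ collisions. Since $n \ge 16d$, we have $dn/2 \le n^2/32 \le 2^{n/4}$. The probability in question is therefore at most
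$$d(n/2)^rq^{-rn/2} \le q^{-rn/4} \le q^{-m^2},$$
as claimed.
\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof-kl}

\begin{proposition}\label{prop:reduction}
In the setting of Theorem \ref{thm:kloosterman}, if $m \ge 1$, then
$$\abs{\Kl_n(\alpha,f,R)} \le \left(E(m,k) + q^{-m^2}\right)\abs{\GL_n(\F)}^d.$$
\end{proposition}

\begin{proof}
Let $\mathfrak{n}$ be the space of tuples $X \in \Mat_n(\F)^d$ with $X_iV \subset W_i$ and $X_iW_i = 0$ for all $i$. Since $X_i^2 = 0$, the matrix $(1+X_i)g_i$ has the same determinant as $g_i$, and its inverse is $g_i^{-1}(1-X_i)$. Let $\Phi^g(X)$ be the value of $\tr f + R$ at the tuple $((1+X_i)g_i)_i$. We translate the Kloosterman sum by $1+X$ and average over $X$. By Lemma \ref{lem:good}, it suffices to show that for good $g$,
\begin{equation}\label{eq:coset}
\Bigl|\frac{1}{\abs{\mathfrak{n}}}\sum_{X \in \mathfrak{n}}\psi(\Phi^g(X))\Bigr| \le E(m,k).
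\end{equation}

Put $D_{x_i} = X_ig_i$ and $D_{x_i^{-1}} = -g_i^{-1}X_i$. For every letter $s$, the image of $D_s$ lies in $W_s$. The function $\Phi^g$ is a polynomial of degree at most $k$ on $\mathfrak{n}$, and
$$\Phi^g_k(X) = \sum_{w = s_1 \cdots s_k} a_w\tr\left(D_{s_1} \cdots D_{s_k}\right).$$

Each $W_t$ occurs at most twice in the domain of each $\sigma_i$. As $g$ is good, the components in $W_t$ of the elements of $\ker\sigma_1,\dots,\ker\sigma_d$ span a space of dimension at most $m$. Choose a decomposition $W_t = W^0_t \oplus W^1_t$ into subspaces of dimension $m$, such that $W_t^0$ contains all these components, and choose a basis of $W^1_t$.

Let $Y = (Y_{s,t})$ be a family of $m \times m$ matrices, indexed by the pairs of letters with $t \neq s^{-1}$. Regard $Y_{s,t}$ as a map $W_t \to W_s$ that vanishes on $W^0_t$ and sends $W^1_t$ to $W^1_s$. For $s = x_i$, consider the map from the domain of $\sigma_i$ to $W_i$ given by
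$$\left((v_t),(v'_t)\right) \mapsto -g_i\sum_{t \ne s}Y_{s^{-1},t}v_t + \sum_{t \ne s^{-1}}Y_{s,t}v'_t.$$
It vanishes on $\ker\sigma_i$, so it descends to the image of $\sigma_i$. Extend it by zero on a fixed complement, and call the result $X_i(Y)$. The component $v_s$ does not appear in the formula, so $X_i(Y)W_i = 0$. We have constructed a linear map $Y \mapsto X(Y) \in \mathfrak{n}$ for which
$$D_s|_{W_t} = Y_{s,t} \qquad \text{for all letters } s,t \text{ with } t \ne s^{-1}.$$

The trace of $D_{s_1} \cdots D_{s_k}$ can be computed on $W_{s_1}$, which contains its image. Since the words of $f$ are cyclically reduced, we get $\Phi^g_k(X(Y)) = \tr f'(Y)$, where
$$f' = \sum_{w = s_1 \cdots s_k} a_w\,y_{s_1,s_2}y_{s_2,s_3} \cdots y_{s_k,s_1}$$
is a polynomial in new noncommuting variables $y_{s,t}$. The map from $w$ to its new word is injective and commutes with rotation, so it preserves $e(w)$. Hence $f'$ is a reduced polynomial of degree $k$.

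For every fixed $X' \in \mathfrak{n}$, the function $\Phi^g(X' + X(Y))$ equals $\tr f'(Y)$ plus a polynomial in $Y$ of degree less than $k$. The average of $\psi(\Phi^g(X' + X(Y)))$ over $Y$ is therefore at most $E(m,k)$ in absolute value. Averaging over $X'$ gives \eqref{eq:coset}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kloosterman}]
Both bounds are trivial if $m = 0$. For $m \ge 1$, the first follows from Proposition \ref{prop:reduction} and Theorem \ref{thm:general}. For the second, put $\theta = k/\sqrt q \le 1/2$. By Theorem \ref{thm:large} if $k \ge 2$, and trivially if $k = 1$, we have $E(m,k) \le 2\theta^{m^2/k-m}$. Moreover, $q^{-m^2} \le \theta^{2m^2} \le \theta^{m^2/k-m}$.
\end{proof}

\subsection{Applications}\label{subsec:applications}

\begin{proof}[Proof of Theorem \ref{thm:traces}]
We may assume that the $w_i$ are cyclically reduced. For every non-zero $c \in \F^M$, the Laurent polynomial $f_c = \sum_i c_iw_i$ is reduced of degree at most $k$. By Fourier inversion,
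$$q^M\Pr\left(\tr w_i(g) = a_i \text{ for all } i\right) - 1 = \sum_{c \neq 0}\psi\Bigl(-\sum_i c_ia_i\Bigr)\frac{\Kl_n(1,f_c,0)}{\abs{\GL_n(\F)}^d}.$$
The inequality now follows from the first bound of Theorem \ref{thm:kloosterman}.

Let $d \ge 2$, and let the $w_i$ represent all the classes in question. There are at most $2(2d-1)^k$ elements of $\Gamma_d$ of length at most $k$. In the first range of $k$, this gives $M \le 2n^{2-\varepsilon}$, while $\lfloor n/(256dk^5) \rfloor^2 \gg_d n^2/(\log n)^{10}$. So the error term tends to zero.

On the other hand, there are at least $(2d-1)^{k-1}$ cyclically reduced words of length $k$. At most $2(2d-1)^{k/2}$ of them are $p$-th powers, and each conjugacy class contains at most $k$ of them. In the second range of $k$, this gives $M/n^2 \to \infty$. The vector of traces takes at most $q^{dn^2}$ of the $q^M$ possible values, so the distance tends to $1$.
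\end{proof}

Finally, Theorems \ref{thm:large} and \ref{thm:general} allow us to replace the term $\tr g$ in the sum of Erd\'elyi and T\'oth by an arbitrary polynomial in the entries of $g$.

\begin{corollary}
Let $x \in \GL_n(\F)$, let $P$ be a polynomial of degree less than $k$ in the entries of $g$, and suppose that $m = \lfloor n/(2k+2) \rfloor \ge 1$. Then
$$\Bigl|\sum_{g \in \GL_n(\F)}\psi\left(P(g) + \tr(xg^{-1})\right)\Bigr| \le \left(E(m,k) + 4q^{-m^2}\right)\abs{\GL_n(\F)}.$$
\end{corollary}

\begin{proof}
Choose disjoint blocks of $2m$ coordinates, numbered $0,\dots,k$. Let $X$ have the matrix $X_i$ in block position $(i-1,i)$ for $1 \le i \le k$, and zeros elsewhere. Replace $g$ by $g(1-X)$ and average over $X$. Since $(1-X)^{-1} = 1 + X + \dots + X^k$, the phase has degree at most $k$ in $X$. Its part of degree $k$ is $\tr(X_1 \cdots X_kc)$, where $c$ is the $(k,0)$ block of $g^{-1}x$.

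If $\rank c \ge m$, choose rectangular matrices $a$ and $b$ with $acb = I_m$. The substitution $X_i = bY_iac$ for $i < k$ and $X_k = bY_ka$ turns this part into $\tr(Y_1 \cdots Y_k)$. As in the proof of Proposition \ref{prop:reduction}, the average over $X$ is then at most $E(m,k)$ in absolute value.

Otherwise $c$ vanishes on an $m$-dimensional subspace of $\F^{2m}$. There are fewer than $4q^{m^2}$ such subspaces. As $g^{-1}x$ is uniform in $\GL_n(\F)$, each of them lies in $\ker c$ with probability at most $q^{-2m^2}$.
\end{proof}

\appendix

\section{Relation to Hall--Littlewood polynomials}\label{app}

We verify the sharpness claims of the introduction, by the generating function method of Gorodetsky and Rodgers \cite[Section 3]{GR}. Let $p \nmid k$, and consider two cases.
\begin{enumerate}
\item $\phi(t) = t^k$ with $k \ge 2$, the matrix $X$ runs over $\Mat_n(\F)$, and $r = k-1$.
\item $\phi(t) = t^k + t^{-k}$, the matrix $X$ runs over $\GL_n(\F)$, and $r = 2k$.
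\end{enumerate}
Put $T_n = \sum_X\psi(\tr\phi(X))$. Let $P$ run over the monic irreducible polynomials, omitting $P = t$ in the second case, and put $\chi(P) = \psi(\sum_{P(\xi)=0}\phi(\xi))$. By Weil's theorem,
$$L(u) = \prod_P\left(1 - \chi(P)u^{\deg P}\right)^{-1} = \prod_{i=1}^r(1 - \omega_iu), \qquad \abs{\omega_i} = \sqrt q.$$

Write $\F_P = \F[t]/(P)$. By the theorem of Reiner and Gerstenhaber, the number of $n \times n$ matrices with characteristic polynomial $\prod_P P^{e_P}$ is
$$\abs{\GL_n(\F)}\prod_P\frac{\abs{\F_P}^{e_P(e_P-1)}}{\abs{\GL_{e_P}(\F_P)}}.$$
Euler's two $q$-series identities then give
$$\sum_{n \ge 0}\frac{T_nu^n}{\abs{\GL_n(\F)}} = \prod_{j \ge 1}L(q^{-j}u) = \prod_{i=1}^r\sum_{e \ge 0}\frac{(-\omega_iu)^e}{(q-1)\cdots(q^e-1)}.$$
Comparing coefficients, we obtain
$$T_n = (-1)^nq^{\binom n2}\sum_{n_1+\dots+n_r=n}\binom{n}{n_1,\dots,n_r}_{\!q}\omega_1^{n_1}\cdots\omega_r^{n_r} = (-1)^nq^{\binom n2}\,\tilde{\mathrm{H}}_{(1^n)}(\omega_1,\dots,\omega_r;q).$$
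For $\phi(t) = t + t^{-1}$, this is the formula of \cite{Z1} at the identity matrix.

The $q$-multinomial coefficient is a monic polynomial in $q$ of degree $\frac12(n^2 - \sum_i n_i^2)$. If $r \mid n$, the term $n_1 = \dots = n_r$ is the only one of largest degree. Hence, for fixed $n$ and $k$,
$$\abs{T_n} \sim q^{n^2 - \frac{n^2}{2r}} \qquad \text{as } q \to \infty.$$
The first case shows that the coefficient $\frac{1}{k-1}$ in Theorem \ref{thm:large} cannot be increased. The second shows that no exponent larger than $n^2/(2k)$ is possible in the second bound of Theorem \ref{thm:kloosterman}.

\begin{thebibliography}{99}

\bibitem{AL} S.~A. Amitsur and J.~Levitzki. Minimal identities for algebras. \emph{Proc. Amer. Math. Soc.} 1, 1950.

\bibitem{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100, 1982.

\bibitem{CHLLTV} E.~Chattopadhyay, P.~Hatami, C.~H. Lee, S.~Lovett, A.~Tal, and E.~Viola. Exponential correlation bounds for polynomials. arXiv:2609.28839.

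\bibitem{WeilI} P.~Deligne. La conjecture de Weil. I. \emph{Publ. Math. IH\'ES} 43, 1974.

\bibitem{WeilII} P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES} 52, 1980.

\bibitem{ELS} D.~El-Baz, M.~Lee, and A.~Str\"ombergsson. Effective equidistribution of primitive rational points on expanding horospheres. arXiv preprint, 2022.

\bibitem{EST} M.~Erd\'elyi, W.~Sawin, and \'A.~T\'oth. The purity locus of matrix Kloosterman sums. \emph{Trans. Amer. Math. Soc.} 377, 2024.

\bibitem{ET} M.~Erd\'elyi and \'A.~T\'oth. Matrix Kloosterman sums. \emph{Algebra Number Theory} 18, 2024.

\bibitem{FL} L.~Fu and X.~Li. Hypergeometric $\mathcal{D}$-modules and exponential sums for reductive groups. arXiv:2411.11215.

\bibitem{GK} O.~Gorodetsky and V.~Kovaleva. Equidistribution of high traces of random matrices over finite fields and cancellation in character sums of high conductor. arXiv:2307.01344.

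\bibitem{GR} O.~Gorodetsky and B.~Rodgers. Traces of powers of matrices over finite fields. \emph{Trans. Amer. Math. Soc.} 374, 2021.

\bibitem{HM} C.~Han and P.~Monsky. Some surprising Hilbert--Kunz functions. \emph{Math. Z.} 214, 1993.

\bibitem{KatzACT} N.~M. Katz. Affine cohomological transforms, perversity, and monodromy. \emph{J. Amer. Math. Soc.} 6, 1993.

\bibitem{KatzSing} N.~M. Katz. Estimates for ``singular'' exponential sums. \emph{Internat. Math. Res. Notices}, 1999.

\bibitem{KL} N.~M. Katz and G.~Laumon. Transformation de Fourier et majoration de sommes exponentielles. \emph{Publ. Math. IH\'ES} 62, 1985.

\bibitem{LS} M.~Larsen and A.~Shalev. Fibers of word maps and some applications. \emph{J. Algebra} 354, 2012.

\bibitem{Laumon} G.~Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES} 65, 1987.

\bibitem{MSS} J.~A. Mingo, P.~\'Sniady, and R.~Speicher. Second order freeness and fluctuations of random matrices. II. Unitary random matrices. \emph{Adv. Math.} 209, 2007.

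\bibitem{Rad} F.~R\u{a}dulescu. Combinatorial aspects of Connes's embedding conjecture and asymptotic distribution of traces of products of unitaries. In \emph{Operator Theory 20}, Theta, 2006.

\bibitem{Sm} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In \emph{Proc. 19th STOC}, 1987.

\bibitem{St} V.~Strassen. Relative bilinear complexity and matrix multiplication. \emph{J. Reine Angew. Math.} 375/376, 1987.

\bibitem{VC} P.~Vrana and M.~Christandl. Entanglement distillation from Greenberger--Horne--Zeilinger shares. \emph{Comm. Math. Phys.} 352, 2017.

\bibitem{Wan} D.~Wan. Higher Kloosterman sums in finite semi-simple algebras. arXiv:2611.37138.

\bibitem{WZ} D.~Wan and D.~Zhang. Betti number bounds for varieties and exponential sums. arXiv:2501.12623.

\bibitem{Weil} A.~Weil. On some exponential sums. \emph{Proc. Nat. Acad. Sci. U.S.A.} 34, 1948.

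\bibitem{Z1} E.~Zelingher. On matrix Kloosterman sums and Hall--Littlewood polynomials. \emph{Trans. Amer. Math. Soc.}, 2025.

\bibitem{Z2} E.~Zelingher. On exotic matrix exponential sums and Bessel--Speh functions. arXiv:2507.06394.

\end{thebibliography}

\end{document}
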